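\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{A Contraction Approach to the Collective Precision\\ of Sparse Noisy Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether $N$ noisy units can keep accurate time when each has a
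bounded number of neighbours and the noise is not small. We show that
every linearly stable oscillation of the mean-field equation survives
on every sufficiently good expander. Over exponentially long times,
the variance of its phase grows at a rate of order $1/N$, with a
constant arbitrarily close to the one for all-to-all coupling. On
infinite Cayley graphs with small spectral radius, the same
contraction estimate produces exactly time-periodic laws. We apply
these results to Kuramoto--Sakaguchi oscillators on random regular
graphs and to a three-state particle system on a tree.
\end{abstract}

\section{Introduction}

A noisy network is usually called synchronized when its units stay
close to each other. \emph{Precision} is a different requirement: two
copies of the whole network, driven by independent noises, should
produce nearly the same collective output for a long time. This is a
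property of incremental stability. For an oscillating network it is
measured by the rate at which the variance of the collective phase
grows.

The idea that $N$ unreliable oscillators can divide this rate by $N$
comes from the study of biological clocks \cite{Win80,Enr80,NTS01}.
On a general graph it is usually derived by linearizing in the noise
at fixed $N$, as in \cite{Cro12}. Pham, Tabareau and Slotine
\cite{PTS09} obtained nonlinear mean square bounds for noisy networks
from contraction theory \cite{LS98}. They later used these bounds to
show that synchronization protects from noise \cite{TSP10}, with an
error that vanishes when the total coupling received by a unit tends
to infinity.

At fixed noise and bounded total coupling, the rigorous theory
concerns dense networks. Periodic solutions of mean-field equations go
back to \cite{Sch86}. Phase diffusion on the time scale $N$ was proved
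for all-to-all plane rotators in \cite{BGP14}, and for all-to-all
systems near a stable cycle in \cite{LP21}. The long-time results of
\cite{Cop22} require degrees that tend to infinity. For bounded
degrees, there are local limits on finite time intervals \cite{LRW23},
and global synchronization of the noise-free Kuramoto model on
expanders \cite{ABK22}. To our knowledge, the $1/N$ law has not been
proved for any general class of nonlinear oscillators at fixed noise
and bounded degree. In that regime the inputs do not average out, and
a positive fraction of the units is out of step at all times. On
lattices, nonlinear effects can even destroy synchronization
\cite{LMM17}.

This paper proves the law for such networks. Apart from smoothness,
compactness of the state space of a unit and non-degeneracy of the
noise, we make two assumptions. The mean-field equation has a linearly
stable cycle, and the coupling matrix is within a small \emph{fixed}
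distance of the averaging matrix in operator norm. We assume no
gradient structure, symmetry or monotonicity. An isolated unit need
not contract or oscillate.

In section~\ref{sec:main} we show that the phase variance grows at
the rate $(D\pm\eps)/N$ up to time $e^{cN}$, where $D$ is the
mean-field constant (theorem~\ref{th:finite}). We then show that on
infinite graphs the law of the network converges to a periodic orbit
(theorem~\ref{th:infinite}), and that this persistence characterizes
non-amenable groups (corollary~\ref{cor:amen}).

Periodic laws are impossible for finite-range particle systems on
$\Z$ \cite{RV96}. The examples known to us on $\Z^3$ use either an
exact rotation symmetry \cite{MS11} or rates of infinite range
\cite{JK14}. Theorem~\ref{th:infinite} gives, on regular trees,
nearest-neighbour examples with three states and positive rates, and
they are stable under perturbation. The corresponding question on
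$\Z^d$ is not settled here.

Section~\ref{sec:comb} shows how admissible networks can be combined,
and section~\ref{sec:ex} works out examples.

\section{Main results}\label{sec:main}

\subsection{Background}

\subsubsection{Stochastic contraction}

Suppose that the symmetric part of the Jacobian of a drift is at most
$-\lambda<0$, and that the noise covariance has trace at most $C$.
Then two trajectories with independent noises satisfy \cite{PTS09}
\begin{equation}\label{eq:pts}
\E|\ba(t)-\bb(t)|^2\le C/\lambda+e^{-2\lambda t}\,\E|\ba(0)-\bb(0)|^2 .
\end{equation}

This cannot be applied to a collective rhythm. The direction of time
translation is neutral, and the Jacobian may be expanding at the units
that are out of step. We shall contract instead the dependence of an
expected future output on the present state of each unit.

The method has several antecedents. Measuring a function by changing
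one site at a time is classical for particle systems \cite{Lig85}. Our
energy inequality is of the type introduced in \cite{BE85}. For
all-to-all coupling, the linearized mean-field equation was used to
bound derivatives of expectations in \cite{DT21}. The new step is
lemma~\ref{lem:key}. It identifies the neutral component exactly, as a
time derivative, so that the errors due to sparsity do not accumulate.

\subsubsection{Mean-field oscillations}

A \emph{unit} has a state $x\in E$, emits a signal $g(x)$ in a
separable real Hilbert space, and receives an input $u$ in the closed
convex hull of $g(E)$. We treat two kinds of units together.
\begin{itemize}
\item \emph{It\^o units.} Here $E=(\R/2\pi\Z)^m$ and
$dx=f(x,u)\,dt+\sigma\,dW$ with $\sigma>0$. The generator is
$L^u\phi=\frac{\sigma^2}{2}\Delta\phi+f(\cdot,u)\cdot\nabla\phi$.
\item \emph{Jump units.} Here $E$ is finite, and the unit jumps to $y$
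at a rate $f_y(x,u)$ that is bounded below by a positive constant.
With $\nabla\phi(x)=(\phi(y)-\phi(x))_{y\in E}$, the generator is
$L^u\phi=f(\cdot,u)\cdot\nabla\phi$.
\end{itemize}
The maps $f$ and $g$ are smooth with bounded derivatives. In both
cases $\Gamma^u(\phi)=L^u(\phi^2)-2\phi L^u\phi$ lies between two
positive multiples of $|\nabla\phi|^2$.

Fix an integer $s>m/2+4$, with $m=0$ for jump units. Let $H$ be the
Sobolev space $H^s(E)$ \emph{modulo constants}, with scalar product
$(\cdot,\cdot)$ and norm $\|\cdot\|$. Write $\|\cdot\|_+$ for the norm
of order $s+1$. For jump units, all these norms are one Euclidean norm
on functions modulo constants. We write
$\pr{\nu}{\phi}=\int\phi\,d\nu$, and $\|\cdot\|_*$ for the dual norm
on signed measures of mass zero. It metrizes weak convergence of
probability measures.

The mean-field equation is
\begin{equation}\label{eq:mf}
\frac{d}{dt}\pr{\mu_t}{\phi}=\pr{\mu_t}{L^{v_t}\phi},\qquad v_t=\pr{\mu_t}{g}.
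\end{equation}
The adjoint of its linearization along a solution is
\[
\cA_t\phi=L^{v_t}\phi+g\cdot\pr{\mu_t}{B_t\nabla\phi},
\qquad B_t(x)=\partial_uf(x,v_t)^T .
\]
For $t\le t'$, let $R_{t,t'}\phi$ be the solution of
$\partial_t\phi_t+\cA_t\phi_t=0$ with $\phi_{t'}=\phi$.
Differentiating (\ref{eq:mf}) in time shows that
$\pr{\dot\mu_t}{R_{t,t'}\phi}=\pr{\dot\mu_{t'}}{\phi}$.

\subsection{The collective precision theorem}

\subsubsection{Settings}

Let $A$ be an $N\times N$ matrix with non-negative entries, zero
diagonal and rows summing to one. In the network with state
$\bx=(x_1,\dots,x_N)$, unit $i$ has its own smooth coefficient $f_i$
and receives the input $u_i=\sum_jA_{ij}g(x_j)$. For It\^o units,
\begin{equation}\label{eq:net}
dx_i=f_i\Big(x_i,\sum_jA_{ij}g(x_j)\Big)dt+\sigma\,dW_i ,
\end{equation}
with independent Wiener processes.

Let $L_i$ and $\Gamma_i$ be the one-unit operators with coefficient
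$f_i(\cdot,u_i)$. Let $\cL$ be the generator of the network and $P_t$
its semigroup. We put
\[
\av_i=\frac1N\sum_i,\qquad \nu_\bx=\av_i\delta_{x_i},\qquad
\nu(t)=\nu_{\bx(t)},
\]
and denote by $J$ the matrix whose entries all equal $1/N$. Our
hypotheses are the following.

\begin{description}
\item[(H1)] Equation (\ref{eq:mf}) has a non-constant periodic
solution $\mu_t$, with least period $\tau$. The compact operator
$R_{0,\tau}$ on $H$ has $1$ as an algebraically simple eigenvalue, and
its other eigenvalues have modulus less than one.
\item[(H2)] The Euclidean operator norm of $A-J$ is at most
$\rho\le1$, and $\|f_i-f\|_{C^{s+6}}\le\rho$ for every $i$.
\end{description}

Hypothesis \textbf{(H1)} is the usual Floquet condition. It provides
a smooth periodic solution $Z_t$ of the adjoint equation, the phase
response function, such that $\pr{\dot\mu_t}{Z_t}=1$ and
\begin{equation}\label{eq:floq}
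\|R_{t,t'}\phi-\pr{\dot\mu_{t'}}{\phi}Z_t\|\le Ce^{-\lambda(t'-t)}\|\phi\|
\end{equation}
for some $\lambda>0$. We decrease $\lambda$ so that it also serves in
lemma~\ref{lem:unit} of the Appendix. Define
\begin{equation}\label{eq:D}
D(\theta)=\pr{\mu_\theta}{\Gamma^{v_\theta}(Z_\theta)},\qquad
D=\frac1\tau\int_0^\tau D(\theta)\,d\theta .
\end{equation}
Since $\mu_\theta$ has full support and $Z_\theta$ is not constant,
$D>0$.

Hypothesis \textbf{(H2)} bounds every entry and every column of
$A-J$. Since $A_{ii}=0$, it gives, in every state,
\begin{equation}\label{eq:A}
N\ge1/\rho,\quad A_{ji}\le2\rho,\quad \sum_jA_{ji}^2\le4\rho,\quad
\av_i|u_i-\pr{\nu_\bx}{g}|^2\le C\rho^2 .
\end{equation}

\begin{defi}
A \emph{phase readout} is a map
$\Theta(\nu)=F(\pr{\nu}{h_1},\dots,\pr{\nu}{h_k})$ with values in
$\R/\tau\Z$, defined near the cycle, such that $F$ and the $h_l$ are
smooth and $\Theta(\mu_\theta)=\theta$.
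\end{defi}

Readouts exist. Indeed, the cycle is a smooth closed curve with no
double point and with $\dot\mu\ne0$. By compactness, finitely many
moments embed it in some $\R^k$, where one can project on the nearest
point.

Fix a readout, and write $\Theta(\bx)=\Theta(\nu_\bx)$. Its
differential $\zeta_\nu=\sum_l\partial_lF\,h_l$ satisfies
$\pr{\dot\mu_\theta}{\zeta_{\mu_\theta}}=1$. Consider the tubes
\[
\cT_\delta=\{\bx:\ \min_\theta\|\nu_\bx-\mu_\theta\|_*\le\delta\}.
\]
Fix $\delta_0>0$ and a smooth function $\chi$ of the same moments,
with values in $[0,1]$ and compact support in the domain of $F$, such
that $\chi=1$ on $\cT_{2\delta_0}$. The \emph{phase count}
$\vartheta(t)$ is the real-valued lift of $\Theta(\bx(t))$, stopped on
leaving $\cT_{\delta_0}$. For jump units we take the lift whose jumps
are $O(1/N)$.

\paragraph{Important remark} The number $\rho$ stays fixed as
$N\to\infty$. Each input therefore keeps fluctuating, and the network
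does not in general converge to a solution of (\ref{eq:mf}).
Comparison with $\mu_t$ leaves an error in the frequency that does not
vanish with $N$. This is why we compare the network with another copy
of itself.

\medskip
Below, $C$, $c$ and the constants in $O(\cdot)$ depend only on the
unit, the cycle and the readout. Constants $C_T$ may also depend on a
time $T\ge1$. We choose first $T$, then $\delta$, then
$\rho\le\delta^2$. By (\ref{eq:A}), the last choice makes $N$ as large
as we wish.

\subsubsection{The basic theorem}

We first show that the network stays near the cycle.

\begin{lemma}\label{lem:track}
Assume \emph{\textbf{(H1)}} and \emph{\textbf{(H2)}}. There is $C_1$
such that the following holds for $T$ large, then $\delta$ and $\rho$
small. If $\|\nu(0)-\mu_\theta\|_*\le\delta$, then outside an event of
probability at most $e^{-c_1N}$, where $c_1=c_1(T,\delta)>0$,
\[
\|\nu(t)-\mu_{\theta+t}\|_*\le C_1\delta\ \text{ for }0\le t\le2T,
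\qquad \bx(t)\in\cT_\delta\ \text{ for }T\le t\le2T .
\]
\end{lemma}

\paragraph{Proof} Shift time so that $\theta=0$, and put
$\eta_t=\nu(t)-\mu_t$. For fixed $\phi$, the martingale
\[
m_t(\phi)=\pr{\nu(t)-\nu(0)}{\phi}-\int_0^t\av_i(L_i\phi)(x_i)\,dt'
\]
has bracket at most $C_T\|\nabla\phi\|_\infty^2/N$ on $[0,2T]$, and
jumps at most $\|\nabla\phi\|_\infty/N$. Also
$|m_t(\phi)|\le C_T\|\phi\|_{C^2}$ surely. The unit ball of $H^{s-2}$
is precompact in $C^2$. Apply Bernstein's inequality for martingales
to a finite net of this ball. Outside an event of probability
$e^{-c_1N}$, we obtain
$|m_t(\phi)|\le\delta^2\|\phi\|_{H^{s-2}}$ for all $\phi$ and all
$t\le2T$.

Let $\bar u=\pr{\nu(t)}{g}$, so that $\bar u-v_t=\pr{\eta_t}{g}$. By
(\ref{eq:A}) and Taylor's formula in $u$,
\begin{align*}
\av_i(L_i\phi)(x_i)&=\pr{\nu(t)}{L^{\bar u}\phi}+O(\rho)\|\phi\|\\
&=\pr{\mu_t}{L^{v_t}\phi}+\pr{\eta_t}{\cA_t\phi}
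+O(\rho+\|\eta_t\|_*^2)\|\phi\|_+ .
\end{align*}

Use the test function $\phi_{t'}=R_{t',t}\phi$ on $[0,t]$.
Lemma~\ref{lem:unit}(a) gives
$\int_0^t\|\phi_{t'}\|_+dt'\le C_T\|\phi\|$. After integration by
parts, the martingale term equals
$m_t(\phi)+\int_0^tm_{t'}(\cA_{t'}\phi_{t'})\,dt'$. Hence
\[
\|\eta_t-R_{0,t}^*\eta_0\|_*\le C_T\Big(\delta^2+\sup_{t'<t}\|\eta_{t'}\|_*^2\Big).
\]

By (\ref{eq:floq}), $\|R_{0,t}^*\eta_0\|_*\le C\delta$ with $C\ge1$.
For small $\delta$, there is thus no first time $t\le 2T$ at which
$\|\eta_t\|_*\ge2C\delta$. This proves the first assertion, with
$C_1=2C$.

Put $z=\pr{\eta_0}{Z_0}=O(\delta)$. Since
$\mu_{t+z}=\mu_t+z\dot\mu_t+O(\delta^2)$, the same estimates give
\[
\|\nu(t)-\mu_{t+z}\|_*\le Ce^{-\lambda t}\delta+C_T\delta^2 .
\]
This is at most $\delta$ on $[T,2T]$. $\Box$

\medskip
We always take $C_1\delta<\delta_0$. Apply the lemma at the times
$0,T,2T,\dots$. A trajectory that starts in $\cT_\delta$ then
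satisfies
\begin{equation}\label{eq:stay}
\bx\in\cT_{C_1\delta}\text{ on }[0,t],\qquad
\bx\in\cT_\delta\text{ on }[T,t],
\end{equation}
except with probability $(1+t)e^{-c_1N}$.

We now introduce the quantity to be contracted. Let $\bx^{i,y}$ be
the state $\bx$ with $x_i$ replaced by $y$.

\begin{defi}
The \emph{sensitivity} of a function $U$ at $\bx$ is the element
$G=(G_i)$ of $H^N$ given by $G_i(y)=N\,U(\bx^{i,y})$.
\end{defi}

Thus $G_i$ is a function of $y$ that depends on the $x_j$ with
$j\ne i$. We write $\nabla G_i$ for its derivative in $y$, and
$\nabla_jG_i$ for its derivative in $x_j$. Set
\[
|G|^2=\av_i\|G_i\|^2,\qquad |\partial G|^2=\av_i\sum_j\|\nabla_jG_i\|^2 .
\]
We identify $\phi\in H$ with $(\phi,\dots,\phi)\in H^N$. From the
definition,
\begin{equation}\label{eq:LU}
\cL U=\av_i(L_iG_i)(x_i),\qquad
\cL(U^2)-2U\cL U=\frac1N\av_i\Gamma_i(G_i)(x_i).
\end{equation}
These expressions do not see additive constants. They therefore make
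sense, through local lifts, when $U$ is the sum of $\Theta$ and a real
function.

\begin{lemma}\label{lem:eq}
Assume \emph{\textbf{(H2)}}, and suppose that $(\partial_t+\cL)U=0$ at
all the states $\bx^{i,y}$. Then at $\bx$, as an identity in $H$,
\begin{equation}\label{eq:G}
(\partial_t+\cL)G_i+L_iG_i+g\cdot w=r_i,
\qquad |r|\le C\sqrt\rho\,(|G|+|\partial G|).
\end{equation}
Here $\cL$ acts on $\bx$, $L_i$ acts on $y$, and
\[
w=\av_jw_j,\qquad w_j=\partial_uf_j(x_j,u_j)^T\nabla G_j(x_j).
\]
\end{lemma}

\paragraph{Proof} Replacing $x_i$ by $y$ does not change $u_i$. It
changes the coefficient of a unit $j\ne i$ by
\[
\beta_{ji}(y)=f_j\big(x_j,u_j+A_{ji}(g(y)-g(x_i))\big)-f_j(x_j,u_j).
\]
The equation for $U$ at $\bx^{i,y}$ therefore reads
\[
(\partial_t+\cL)G_i(y)+L_iG_i(y)
+\sum_{j\ne i}\beta_{ji}(y)\cdot N\nabla_jU(\bx^{i,y})=0 .
\]
In this sum,
\begin{align*}
N\nabla_jU(\bx^{i,y})&=\nabla G_j(x_j)+\nabla_jG_i(y)-\nabla_jG_i(x_i),\\
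\beta_{ji}&=A_{ji}\,\partial_uf_j(x_j,u_j)\,(g-g(x_i))+O(A_{ji}^2)
\quad\text{in }C^s .
\end{align*}
Terms that do not depend on $y$ vanish in $H$. Consequently
\[
\|r_i\|\le C\Big|\sum_jA_{ji}w_j-w\Big|+C\sum_jA_{ji}^2\|G_j\|
+C\sum_jA_{ji}\|\nabla_jG_i\| .
\]

Take the root mean square over $i$. The first term gives at most
$C\rho|G|$, because $(A-J)^T$ has norm at most $\rho$. So does the
second, because $A_{ji}\le2\rho$ and $A^T$ has norm at most $2$. The
third gives at most $C\sqrt\rho\,|\partial G|$, by the Cauchy--Schwarz
inequality and (\ref{eq:A}). $\Box$

\medskip
The next lemma is the contraction estimate. Let $U$ solve
$(\partial_t+\cL)U=0$ on $[0,T]\times\cT_{2\delta_0}$. Let $G$ be a
smooth extension of its sensitivity to $[0,T]\times E^N$. Define $r$
everywhere by the identity in (\ref{eq:G}), and let $M$ be an upper
bound for $|G|$ and $|r|$. Along a trajectory, write $G(t)$ for
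$G(t,\bx(t))$, and set
\[
Q=(\E|G(T)|^2)^{1/2}+Me^{-c_1N/4}.
\]

\begin{lemma}\label{lem:key}
Assume \emph{\textbf{(H1)}} and \emph{\textbf{(H2)}}, and let
$\eps>0$. Take $T$ large, then $\delta$ and $\rho$ small. If $\bx(0)$
is deterministic and $\|\nu(0)-\mu_\theta\|_*\le\delta$, then
\begin{gather}
\sup_{t\le T}\E|G(t)|^2+\E\int_0^T|\partial G|^2dt\le C_TQ^2,\label{eq:energy}\\
|G(0)-\omega Z_\theta|\le\eps Q,\qquad\text{where }\ \omega=\cL U(0,\bx(0)).\label{eq:key}
\end{gather}
Inequality (\ref{eq:energy}) also holds, with the same $C_T$, on any
shorter time interval.
\end{lemma}

\paragraph{Proof} Take $\theta=0$, and let $\Omega$ be the good event
of lemma~\ref{lem:track}. For large $N$,
\begin{equation}\label{eq:bad}
M^2\,\mathbb{P}(\Omega^c)\le\delta^2Q^2 .
\end{equation}

\textbf{Step 1: energy.} Lemma~\ref{lem:unit}(a), the bound
$|w|\le C|G|$ and the lower bound on $\Gamma_j$ give
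\[
(\partial_t+\cL)|G|^2\ge c|\partial G|^2-C|G|^2-2|G||r| .
\]
On $\cT_{\delta_0}$, lemma~\ref{lem:eq} applies, and
$2|G||r|\le\frac c2|\partial G|^2+C|G|^2$. Elsewhere
$2|G||r|\le2M^2$. Dynkin's formula, Gronwall's lemma backwards in
time and (\ref{eq:bad}) now prove (\ref{eq:energy}). It follows that
\begin{equation}\label{eq:r}
\E\int_0^T|r|^2dt\le C_T\delta^2Q^2 .
\end{equation}

\textbf{Step 2: the units have nearly equal sensitivities.} Let
$S^i_{t,t'}$ be the backward propagator on $H$ of the operators $L_i$,
evaluated along the input $u_i$ that unit $i$ actually receives. It is
adapted in $t'$, and $\partial_{t'}S^i_{t,t'}=S^i_{t,t'}L_i(t')$. By
lemma~\ref{lem:unit}(b), its norm is at most $Ce^{-\lambda(t'-t)}$,
\emph{whatever this input is}.

Apply the product rule to $S^i_{t,t'}G_i(t')$ and use (\ref{eq:G}).
Writing $\E_t$ for conditional expectation at time $t$, we get
\[
G_i(t)=\E_t\Big[S^i_{t,T}G_i(T)
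+\int_t^TS^i_{t,t'}\big(g\cdot w(t')-r_i(t')\big)dt'\Big].
\]
Let $S_{t,t'}$ be the deterministic propagator of $L^{v_t}$, and put
\[
\phi(t)=\E_t\int_t^TS_{t,t'}\big(g\cdot w(t')\big)dt' .
\]
Since $g$ is smooth, $\|\phi(t)\|_+\le C_TM$ and
$\E\|\phi(t)\|_+^2\le C_TQ^2$.

By lemma~\ref{lem:unit}(c),
\[
\|(S^i_{t,t'}-S_{t,t'})(g\cdot w)\|
\le C|w|\int_0^T\big(\rho+|u_i(t'')-v_{t''}|\big)dt'' .
\]
On $\Omega$ we have $\av_i|u_i(t'')-v_{t''}|^2\le C\delta^2$, by
(\ref{eq:A}). Combining this with (\ref{eq:energy}), (\ref{eq:bad})
and (\ref{eq:r}) yields
\begin{equation}\label{eq:flat}
\big(\E|G(t)-\phi(t)|^2\big)^{1/2}\le\big(Ce^{-\lambda(T-t)}+C_T\delta\big)Q .
\end{equation}

\textbf{Step 3: the common sensitivity obeys the adjoint equation.}
In the definition of $w(t)$, replace $G_j$ by $\phi(t)$. Then replace
$\partial_uf_j(x_j,u_j)^T$ by $B_t(x_j)$, and $\nu(t)$ by $\mu_t$.
This gives
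\[
|w(t)-\pr{\mu_t}{B_t\nabla\phi(t)}|
\le C|G(t)-\phi(t)|+C(\delta+\mathbf{1}_{\Omega^c})\|\phi(t)\|_+ .
\]

The deterministic function $\psi(t)=\E\phi(t)$ satisfies $\psi(T)=0$
and $\partial_t\psi+L^{v_t}\psi=-g\cdot\E w$. Hence
\[
\partial_t\psi+\cA_t\psi=-k(t),\qquad
\|k(t)\|\le\big(Ce^{-\lambda(T-t)}+C_T\delta\big)Q .
\]
In particular $\phi(0)=\psi(0)=\int_0^TR_{0,t}k(t)\,dt$. Put
$z=\int_0^T\pr{\dot\mu_t}{k(t)}dt$, so that $|z|\le C_TQ$. From
(\ref{eq:floq}) and (\ref{eq:flat}),
\begin{equation}\label{eq:z}
|G(0)-zZ_0|\le\eps'Q,\qquad \eps'=CTe^{-\lambda T}+C_T\delta .
\end{equation}

\textbf{Step 4: identification of $z$.} We have
\[
\av_i(L_iZ_0)(x_i(0))=\pr{\mu_0}{L^{v_0}Z_0}+O(\delta)
=\pr{\dot\mu_0}{Z_0}+O(\delta)=1+O(\delta).
\]
Insert (\ref{eq:z}) into the first formula of (\ref{eq:LU}). Since
$\|\cdot\|$ controls two derivatives uniformly,
$|\omega-z|\le C\eps'Q+C_T\delta Q$. Choosing $T$ and then $\delta$
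proves (\ref{eq:key}). $\Box$

\medskip
The number $\omega$ equals $-\partial_tU$, which itself solves the
backward equation. It can therefore be bounded over arbitrarily long
times without loss. This leads to the main theorem.

\begin{theorem}[Collective precision]\label{th:finite}
Assume \emph{\textbf{(H1)}}, fix a readout, and let $\eps>0$. There
are positive constants $\delta_\eps,\rho_\eps,c_\eps,C_\eps$ such that
the following holds for every network, of any size $N$, satisfying
\emph{\textbf{(H2)}} with $\rho\le\rho_\eps$.

Let $\ba$ and $\bb$ be trajectories with independent noises and
deterministic initial states. Suppose that both initial empirical
measures are within $\delta_\eps$ of $\mu_\theta$, and start both
phase counts at the lift nearest to $\theta$. Then, for all
$0\le t\le e^{c_\eps N}$:
\begin{enumerate}
\item[(i)] $\ba$ stays in $\cT_\eps$ on $[0,t]$ with probability at
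least $1-e^{-c_\eps N}$;
\item[(ii)]
$\displaystyle\Big|\Var\vartheta_\ba(t)-\frac{Dt}{N}\Big|\le\frac{\eps t+C_\eps}{N}$;
\item[(iii)] $|\E\vartheta_\ba(t)-\E\vartheta_\bb(t)|\le\eps$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:main}
\E\big(\vartheta_\ba(t)-\vartheta_\bb(t)\big)^2
\le\eps^2+\frac{2(D+\eps)t+2C_\eps}{N},
\end{equation}
and the term $\eps^2$ can be dropped if $\ba(0)=\bb(0)$.
\end{theorem}

\paragraph{Proof} It suffices to obtain the conclusions with $C\eps$
in place of $\eps$, for $\eps\le1/2$. Choose $T$, a multiple of
$\tau$, and $\delta\le\eps$ as in lemmas~\ref{lem:track}
and~\ref{lem:key}. Put $\delta_\eps=\delta/2$. Denote the final time
by $t_*$, and assume $t_*\le e^{c_1N/16}$. Statement (i) follows from
(\ref{eq:stay}).

\textbf{The expected final phase.} The sensitivity of $\Theta$ is
$\zeta_{\nu_\bx}+O(1/N)$. By (\ref{eq:LU}), the function
\[
\ell=\chi\,\cL\Theta+1-\chi
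\]
is bounded by $C$. The computation of Step 4 shows that
$\ell=1+O(\delta)$ on $\cT_{C_1\delta}$. Define
\[
V(t,\cdot)=\int_0^{t_*-t}P_{t'}\ell\,dt',\qquad U=\Theta+V .
\]
On $\cT_{2\delta_0}$ we have $(\partial_t+\cL)U=0$ and
$\cL U=P_{t_*-t}\ell$. By (\ref{eq:stay}),
\begin{equation}\label{eq:omega}
\cL U=1+O(\delta)\quad\text{on }[0,t_*]\times\cT_\delta .
\end{equation}

Let $G$ be the sensitivity of $V$ plus $\chi$ times that of $\Theta$.
By lemma~\ref{lem:reg}(a) we may take $M=N^C(1+t_*)$. Thus
$Me^{-c_1N/4}$ is exponentially small in $N$.

Let $K(t)=\sup_{\cT_\delta}|G(t,\cdot)|$. Since $|G(t_*,\cdot)|\le C$,
inequality (\ref{eq:energy}) gives $K(t)\le C_T$ for $t\ge t_*-T$. For
earlier times, lemma~\ref{lem:track}, (\ref{eq:key}) and
(\ref{eq:omega}) give
\[
K(t)\le C+\eps\,(K(t+T)+1).
\]
Hence $K(t)\le C+C_T2^{-(t_*-t)/T}$. Using (\ref{eq:key}) once more,
\begin{equation}\label{eq:GZ}
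|G(t,\bx)-Z_{\Theta(\bx)}|\le C\eps+C_T2^{-(t_*-t)/T}
\qquad(\bx\in\cT_\delta,\ t\le t_*).
\end{equation}

\textbf{The variance.} Lift $U(t,\bx(t))$ to $\R$, and stop it at the
exit from $\cT_{\delta_0}$. This is a martingale. Its value at $t_*$
is $\vartheta(t_*)$ if there has been no exit, and differs from
$\vartheta(t_*)$ by at most $Ct_*$ otherwise. By (\ref{eq:LU}), $N$
times its bracket grows at the rate $\av_i\Gamma_i(G_i)(x_i)$.

Consider the event on which lemma~\ref{lem:track} succeeds at each of
the times $0,T,2T,\dots$ up to $t_*$. On this event, for $t\ge T$,
(\ref{eq:GZ}) shows that the rate equals
\[
D(\Theta(\bx(t)))+O(\eps)+O\big(C_T2^{-(t_*-t)/T}\big).
\]
On each block $[kT,(k+1)T]$, the difference $\Theta(\bx(t))-t$ is
constant up to $O(\delta)$. The average of $D(\Theta(\bx(t)))$ over
the block is therefore $D+O(\delta)$.

The first block contributes at most $C_T$ in expectation, by
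(\ref{eq:energy}). An incomplete last block also contributes at most
$C_T$. On the complementary event, whose probability is at most
$(1+t_*)e^{-c_1N}$, the rate is at most $CM^2$. By our bound on $t_*$,
this event and the correction at $t_*$ change the variance by an
exponentially small amount. This proves (ii).

\textbf{The mean.} Up to an exponentially small error,
$\E\vartheta(t_*)=\vartheta(0)+V(0,\bx(0))$, and
$\vartheta(0)=\theta+O(\delta)$. It remains to compare the two values
of $V$. Choose $t_\eps$, independently of $\delta$, so that
$C_T2^{-t_\eps/T}\le\eps$. If $t_*\le t_\eps$, both values are
$t_*+O(\delta t_\eps)$, which is enough for small $\delta$.

Otherwise, let $\bx^\alpha$ have independent coordinates, equal to
$b_i(0)$ with probability $\alpha$ and to $a_i(0)$ with probability
$1-\alpha$. Hoeffding's inequality and a finite net show that
$\|\nu_{\bx^\alpha}-\mu_\theta\|_*\le\delta$, except with probability
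$e^{-c_2N}$, where $c_2=c_2(\delta)>0$. We take $c_\eps\le c_2/2$.
With $G^V$ the sensitivity of $V(0,\cdot)$ at $\bx^\alpha$,
\begin{equation}\label{eq:russo}
\frac{d}{d\alpha}\E V(0,\bx^\alpha)
=\E\av_i\big[G^V_i(b_i(0))-G^V_i(a_i(0))\big].
\end{equation}
By (\ref{eq:GZ}), the right-hand side is
\[
\pr{\nu_{\bb(0)}-\nu_{\ba(0)}}{Z_\theta-\zeta_{\mu_\theta}}+O(\eps)=O(\eps).
\]
Integrating over $\alpha\in[0,1]$ proves (iii). Finally,
(\ref{eq:main}) follows from independence. $\Box$

\subsubsection{Generalization to infinite networks}

Theorem~\ref{th:finite} suggests that an infinite network keeps
perfect time. To make this precise we replace \textbf{(H2)} by the
following hypothesis.

\begin{description}
\item[(H2')] The units are indexed by a countable group $\G$ with
identity $o$. One has $A_{ij}=p(i^{-1}j)$, where $p$ is a finitely
supported probability with $p(o)=0$, and the norm of $A$ on
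$\ell^2(\G)$ is at most $\rho$. All units have the same coefficient
$f_o$, and $\|f_o-f\|_{C^{s+6}}\le\rho$.
\end{description}

\begin{defi}
A random field $(F_i)_{i\in\G}$ is a \emph{factor} if it is a
measurable function of independent, identically distributed labels
attached to the sites, and this function commutes with left
translations.
\end{defi}

If $\bx(0)$ is a factor, so is $\bx(t)$: one adds the driving Wiener
or Poisson processes to the labels. The next fact is known (see for
instance \cite{KT08}), and we include its short proof.

\begin{lemma}\label{lem:factor}
Under \emph{\textbf{(H2')}}, every square integrable Hilbert-valued
factor satisfies
\[
\E\Big|\sum_jA_{oj}F_j-\E F_o\Big|^2\le\rho^2\,\E|F_o|^2 .
\]
The same holds with $A_{jo}$ in place of $A_{oj}$.
\end{lemma}

\paragraph{Proof} Take the orthogonal Hoeffding decomposition of
$F_o-\E F_o$. Its terms are indexed by the finite non-empty sets
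$\Lambda\subset\G$. Let $n(\Lambda)$ be their $L^2$ norms. The
left-hand side is at most
\[
\sum_\Lambda\Big(\sum_jp(j)\,n(j^{-1}\Lambda)\Big)^2 .
\]
Each $\Lambda$ has a finite stabilizer. So $\ell^2$ of its orbit
embeds in $\ell^2(\G)$, isometrically up to a constant factor. There
the sum over $j$ becomes left convolution by $p$, which is conjugate
to $A$ by inversion. For the second assertion, use $A^T$. $\Box$

\begin{theorem}[Periodic laws]\label{th:infinite}
Assume \emph{\textbf{(H1)}}, and let $\eps>0$. If
\emph{\textbf{(H2')}} holds with $\rho$ small enough, there are
translation invariant laws $(\Pi_t)_{t\in\R}$ on $E^\G$ such that:
\begin{enumerate}
\item[(i)] $\Pi_tP_{t'}=\Pi_{t+t'}$ for all $t'\ge0$;
\item[(ii)] $t\mapsto\Pi_t$ is non-constant and periodic, its least
period is within $\eps$ of $\tau$, and its one-unit marginals are
within $\eps$ of the cycle;
\item[(iii)] if the units start independently with law $\mu_0$, then
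for some $\gamma>0$ and every smooth function $\varphi$ of finitely
many units,
\[
|\E\varphi(\bx(t))-\pr{\Pi_t}{\varphi}|\le C_\varphi e^{-\gamma t}.
\]
\end{enumerate}
The threshold for $\rho$ does not depend on $\G$ or on $p$.
\end{theorem}

\paragraph{Proof} \textbf{Transfer of the lemmas.} Let $\bx(0)$ be
any factor. Read $\av_iF_i$ as $\E F_o$, and $\nu(t)$ as the law of
$x_o(t)$. Fix $\varphi$ and a final time $t_*$, and let $\varphi_k$,
$k\in\G$, be the translates of $\varphi$. Define
\[
G_i(t,\bx)(y)=\sum_{k\in\G}
\big[P_{t_*-t}\varphi_k(\bx^{i,y})-P_{t_*-t}\varphi_k(\bx)\big].
\]
By lemma~\ref{lem:reg}(b), this sum and its derivatives converge
absolutely, and Dynkin's formula applies to them. With
$|G|^2=\E\|G_o\|^2$, the proofs of
lemmas~\ref{lem:track}--\ref{lem:key} carry over as follows.
\begin{itemize}
\item The bound on $A-J$ was applied to two fields, $g(x_j)$ and
$w_j$. Both are factors, so lemma~\ref{lem:factor} replaces it. The
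other two terms of $r_o$ are bounded using $\sum_jA_{jo}^2\le\rho^2$
and translation invariance.
\item The martingale $m_t$ disappears, since $\nu(t)$ is now an
expectation. So lemma~\ref{lem:track} has no exceptional event.
\item Identity (\ref{eq:G}) holds in every state, by summation over
$k$. In lemma~\ref{lem:key}, both $w$ and $\phi$ are deterministic,
and we may take $Q=|G(T)|$.
\end{itemize}

By translation invariance, the number $\omega$ at any time $t\le t_*$
is
\[
\E(L_oG_o)(x_o(t))=\E\,\cL P_{t_*-t}\varphi(\bx(t))=\E\,\cL\varphi(\bx(t_*)).
\]
Suppose that $\nu(0)$ is within $\delta$ of the cycle. Iterate
(\ref{eq:key}) with contraction factor $1/2$, and use
(\ref{eq:energy}) on the last interval. We obtain
\begin{equation}\label{eq:decay}
\E\,\cL\varphi(\bx(t_*))=0\quad\Longrightarrow\quad
|G(0)|\le C_T2^{-t_*/T}|G(t_*)| .
\end{equation}
Moreover, the lift of $\Theta(\nu(t))$ has derivative
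\begin{equation}\label{eq:speed}
\E(L_o\zeta_{\nu(t)})(x_o(t))=1+O(\delta).
\end{equation}

\textbf{Comparison of successive turns.} Now start from independent
units of law $\mu_0$. Let $t(\theta)$ be the time at which the lifted
phase equals $\theta$, and put
$n_\varphi(\theta)=\E\varphi(\bx(t(\theta)))$.

Let $\bx^0=\bx(0)$, and let $\bx^1$ be an independent copy of
$\bx(t(\tau))$. Apply lemma~\ref{lem:track} with a radius much smaller
than $\delta$. For small $\rho$, the marginal of $\bx^1$ is then
within $\delta$ of $\mu_0$. Form $\bx^\alpha$ by choosing $x^1_i$ with
probability $\alpha$ and $x^0_i$ otherwise, independently at each
site. This is a factor whose marginal is within $\delta$ of $\mu_0$.

For the network started from $\bx^\alpha$, let $n(t,\alpha)$ be the
expectation of $\varphi$, and let $\vartheta(t,\alpha)$ be the lifted
phase, started near $0$. Both functions are $C^1$, by
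lemma~\ref{lem:reg}(b).

Fix $(t_*,\alpha)$, and let
$\kappa=\partial_tn/\partial_t\vartheta$ at this point. By
(\ref{eq:speed}), $|\kappa|\le2\sup|\cL\varphi|$. The function
\[
\widetilde\varphi(\bx)=\varphi(\bx)-\kappa\,\zeta_{\nu(t_*)}(x_o)
\]
satisfies the condition in (\ref{eq:decay}). Let $G$ be its
sensitivity, so that $|G(t_*)|\le C_\varphi$. Differentiating in
$\alpha$ site by site, as in (\ref{eq:russo}), and using translation
invariance,
\[
|\partial_\alpha n-\kappa\,\partial_\alpha\vartheta|
=\big|\E[G_o(0,\bx^\alpha)(x^1_o)-G_o(0,\bx^\alpha)(x^0_o)]\big|
\le C_\varphi2^{-t_*/T}.
\]

The left-hand side is the absolute value of the derivative of $n$
along a level curve $\vartheta(t,\alpha)=\theta$. For $\theta\ge1$,
(\ref{eq:speed}) shows that this curve is a graph over
$\alpha\in[0,1]$ on which $t\ge\theta/2$. By the Markov property, the
values of $n$ at its two ends are $n_\varphi(\theta)$ and
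$n_\varphi(\theta+\tau)$. Therefore
\begin{equation}\label{eq:turn}
|n_\varphi(\theta+\tau)-n_\varphi(\theta)|\le C_\varphi2^{-\theta/(2T)}.
\end{equation}

\textbf{Passage to the limit.} The space $E^\G$ is compact. By
(\ref{eq:turn}), the law at time $t(\theta+k\tau)$ converges as
$k\to\infty$, exponentially fast on each $\varphi$. The limit
$\pi_\theta$ is $\tau$-periodic in $\theta$.

The speed (\ref{eq:speed}) is a smooth function of finitely many of
the $n_\varphi$. Hence $t'(\theta)$ approaches a $\tau$-periodic
function exponentially fast. After integration, $t(\theta)$ is
exponentially close to an increasing function $\bar t(\theta)$ such
that
\[
\bar t(\theta+\tau)=\bar t(\theta)+\tau_*,\qquad \tau_*=\tau+O(\delta).
\]

Set $\Pi_{\bar t(\theta)}=\pi_\theta$. Since $\E\varphi(\bx(t))$ is
Lipschitz in $t$, (iii) follows. The Feller property then gives (i).
The marginal of $\pi_\theta$ is within $C_1\delta$ of the cycle and
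has readout $\theta$. So the least period is $\tau_*$, and (ii) holds.
$\Box$

\subsection{Strength of the theorems}

\subsubsection{Optimality of the bounds}

Statement (ii) of theorem~\ref{th:finite} is two-sided and $D>0$, so
the order $1/N$ is exact. The complete graph has $\rho=1/(N-1)$, so
$D$ is the limiting constant for all-to-all coupling. Thus a number of
connections per unit that depends on $\eps$, but not on $N$, achieves
the precision of all-to-all coupling to within $\eps$.

The exponential order of the time horizon is also exact. Compare the
network with independent units by Girsanov's formula. From any state,
all units gather near a given point in unit time with probability at
least $e^{-CN}$. For small $\eps$ such a state lies outside
$\cT_\eps$, so the expected exit time is at most $e^{CN}$.

\subsubsection{No such theorem without expansion}

A large degree cannot replace the spectral condition. On Cayley
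graphs, with $A$ the normalized adjacency matrix, the dividing line is
exact.

\begin{cor}\label{cor:amen}
A finitely generated group is non-amenable if and only if the
following holds. For every unit and cycle satisfying
\emph{\textbf{(H1)}}, and every $\eps>0$, the network on some Cayley
graph of the group has a non-constant periodic family of laws whose
marginals stay within $\eps$ of the cycle.
\end{cor}

\paragraph{Proof} A finitely generated non-amenable group has finite
symmetric generating sets with arbitrarily small spectral radius
\cite{Tho15}. So theorem~\ref{th:infinite} applies.

Conversely, attach a spin $\pm1$ to the three-state unit of
section~\ref{sec:three}. At each update, also draw a new spin,
independently of the new three-state value. Give it the mean
$\tanh(\beta z+h)$, where $z$ is the average spin of the neighbours.

For $\beta>1$ and small $h>0$, the equation
$\dot z=\tanh(\beta z+h)-z$ has a negative, linearly stable
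equilibrium. In the mean-field equation the two marginals evolve
autonomously, and the remaining components relax at rate one. So there
is a cycle that satisfies \textbf{(H1)} and has negative mean spin.

On a Cayley graph, the spins follow the heat-bath dynamics of a
ferromagnetic Ising model in the field $h$. On an amenable transitive
graph this model has a unique Gibbs measure when $h\ne0$ \cite{JS99},
and its mean spin is positive for $h>0$. The dynamics is attractive,
so it converges to that measure from every initial law
\cite[Chapters III and IV]{Lig85}. The marginals therefore cannot stay
near the cycle. $\Box$

\subsection{Contracting populations}

If the mean-field equation has a stable equilibrium, there is no
neutral direction. We then obtain a bound of the form (\ref{eq:pts})
for population averages.

\begin{cor}\label{cor:eq}
Let $\mu$ be a stationary solution of (\ref{eq:mf}) such that
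$\|R_{t,t'}\|\le Ce^{-\lambda(t'-t)}$. There are
$\delta_1,\rho_1,\gamma>0$ with the following property. Assume
\emph{\textbf{(H2)}} with $\rho\le\rho_1$. Let $\ba$ and $\bb$ have
independent noises, and deterministic initial states whose empirical
measures are within $\delta_1$ of $\mu$. Then, for smooth $\phi$ and
$t\le e^{\gamma N}$,
\[
\E\pr{\nu_{\ba(t)}-\nu_{\bb(t)}}{\phi}^2\le C_\phi\Big(\frac1N+e^{-\gamma t}\Big).
\]
\end{cor}

\paragraph{Proof} Lemmas~\ref{lem:track}--\ref{lem:key} hold with
$\dot\mu=0$ and $Z=0$, and Step 4 is not needed. Take
$U(t,\cdot)=P_{t_*-t}\pr{\nu_\cdot}{\phi}$. Then $M$ is polynomial in
$N$, and iteration of (\ref{eq:key}) gives
\[
K(t)\le C_\phi\big(2^{-(t_*-t)/T}+e^{-c_1N/8}\big).
\]
As in the proof of theorem~\ref{th:finite}, the bracket formula
(\ref{eq:LU}) bounds each variance by $C_\phi/N$. The interpolation
(\ref{eq:russo}) bounds the difference of the means by $CK(0)$ plus an
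exponentially small term. $\Box$

\paragraph{Remarks}
\begin{itemize}
\item Only the population is assumed to be stable, and only locally.
The drift of the network may have unstable equilibria and several
attractors.
\item Compactness of $E$ and non-degeneracy of the noise enter through
the Appendix and the energy inequality. Unbounded units and degenerate
noise, as in the FitzHugh--Nagumo example of \cite{PTS09}, are not
covered. We have not estimated the threshold for $\rho$ numerically.
\end{itemize}

\section{Combinations of networks}\label{sec:comb}

Write $\rho(A)$ for the norm of $A-J$. This number is easy to control
when networks are combined.

\paragraph{Parallel combination} If $A'$ is doubly stochastic, then
$\rho(A')\le1$. Hence
\[
\rho\big((1-\alpha)A+\alpha A'\big)\le\rho(A)+\alpha .
\]
Any balanced wiring without self-loops, directed or not, can therefore
be added with a small weight that does not depend on $N$.

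\paragraph{Series combination} If $A$ and $A'$ are doubly stochastic,
then $AA'-J=(A-J)(A'-J)$, so $\rho(AA')\le\rho(A)\rho(A')$. The
product may have a non-zero diagonal. Deleting it and renormalizing
the rows changes the matrix by $O(\rho(AA')+1/N)$ in norm, when this
quantity is small.

Consequently, theorem~\ref{th:finite} applies to the large members of
\emph{any} family of regular graphs with $\rho(A)\le1-\kappa$ and
$\kappa>0$, provided that inputs are averaged over paths of a suitable
fixed length. Bounded degrees remain bounded.

\section{Some examples}\label{sec:ex}

\subsection{Kuramoto--Sakaguchi oscillators on random regular graphs}

On a $d$-regular graph, consider
\begin{equation}\label{eq:kur}
dx_i=\Big(\omega_i+e_i\sin x_i+\frac Kd\sum_{j\sim i}\sin(x_j-x_i+\alpha)\Big)dt
+\sigma\,dW_i ,\qquad K>\sigma^2 .
\end{equation}
Take $g=(\cos,\sin)$. As the reference unit, take
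$\omega_i=\omega_0>0$ and $e_i=\alpha=0$.

The mean-field equation has a rotating wave $q(x-\omega_0t)$, with
\[
q(x)=\frac{e^{\kappa\cos x}}{2\pi I_0(\kappa)},\qquad
\kappa=\frac{2K}{\sigma^2}\frac{I_1(\kappa)}{I_0(\kappa)}>0,
\]
where $I_0$ and $I_1$ are the modified Bessel functions. In the
rotating frame, the linearization on functions of mean zero is
self-adjoint in a weighted $H^{-1}$ space and has compact resolvent.
Its kernel is spanned by $q'$, and its other eigenvalues are negative
\cite{BGP10}. Its eigenfunctions are smooth, so \textbf{(H1)} holds.

Substitution in the adjoint equation shows that, in this frame,
\[
\omega_0Z'=\frac{1-(2\pi I_0(\kappa)^2q)^{-1}}{1-I_0(\kappa)^{-2}},
\qquad\text{so that}\qquad
\omega_0^2D=\frac{\sigma^2}{1-I_0(\kappa)^{-2}} .
\]
This is the all-to-all constant found in \cite{BGP14}.

For fixed $d\ge3$ and $\eta>0$, the non-trivial adjacency eigenvalues
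of a uniform random $d$-regular graph have modulus at most
$2\sqrt{d-1}+\eta$, with probability tending to one as $N\to\infty$
\cite{Fri08}. Thus $\rho(A)\le3/\sqrt d$ for most such graphs.

Given $\eps$, fix $d$ large enough, and let $|\omega_i-\omega_0|$,
$|e_i|$ and $|\alpha|$ be below a small constant. Let $\Psi(t)$ be the
unwrapped argument of $\av_je^{\mathrm{i}x_j}$, stopped as above. For
initial states near the wave, theorem~\ref{th:finite} gives
\[
\Big|N\Var\Psi(t)-\frac{\sigma^2t}{1-I_0(\kappa)^{-2}}\Big|\le\eps t+C_\eps
\qquad(t\le e^{c_\eps N}).
\]
In general, system (\ref{eq:kur}) has neither a gradient structure nor
a rotation symmetry. No smallness of $\sigma$ is required beyond
$K>\sigma^2$, so phase slips of individual oscillators may be
frequent.

\subsection{General pair couplings}

Every network with drift $\sum_jA_{ij}\Phi(x_i,x_j)$, where $\Phi$ is
smooth on $E\times E$, has the form (\ref{eq:net}). Expand
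$\Phi(x,y)=\sum_k\Phi_k(x)e^{\mathrm{i}k\cdot y}$, omit the zero
terms, and put $n_k=\|\Phi_k\|_\infty^{1/2}$. Define
\[
g(y)=(n_ke^{\mathrm{i}k\cdot y})_k\in\ell^2,\qquad
f(x,u)=\operatorname{Re}\sum_k\Phi_k(x)u_k/n_k .
\]
The $n_k$ decay faster than any power of $|k|$, and interpolation
gives $\|\Phi_k\|_{C^l}\le C_ln_k^{3/2}$ for every $l$. So $f$ and $g$
are smooth, and our theorems apply whenever \textbf{(H1)} holds.

\subsection{A three-state clock on a tree}\label{sec:three}

Let $E=\{1,2,3\}$, and let $g(y)$ be the $y$-th basis vector of
$\R^3$. The input $u$ is then the distribution of states among the
neighbours. At rate one, a unit draws a new state from a probability
vector $f(u)$ with positive entries. The mean-field equation is
$\dot u=f(u)-u$.

Use an affine complex coordinate $z$ on the simplex, centred at the
barycentre. For small $a>0$, let $f$ be given on $\{|z|\le2a\}$ by
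\[
z\longmapsto z+(a^2-|z|^2+\mathrm{i})\,z ,
\]
and extend it smoothly with values in the interior of the simplex. The
circle $|z|=a$ is a cycle of period $2\pi$, with multipliers $1$ and
$e^{-4\pi a^2}$. So \textbf{(H1)} holds.

The $d$-regular tree is a Cayley graph, and its normalized adjacency
operator has norm $2\sqrt{d-1}/d$ \cite{Kes59}. For every large $d$,
theorem~\ref{th:infinite} therefore applies to this nearest-neighbour
particle system, whose rates are positive and do not depend on time.
Started from a suitable product measure, its law converges to a
non-constant periodic orbit. The same remains true after any
sufficiently small smooth change of $f$.

\appendix
\section{Appendix}

\subsection{One unit with an arbitrary input}

\begin{lemma}\label{lem:unit}
Let $L(t)$ be the generator of a unit with coefficient $\beta(t,x)$ in
place of $f$. Assume that $\beta$ is measurable in $t$, bounded in
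$C^{s+1}$ and, for jump units, bounded below by a positive constant.
Let $S_{t,t'}$ be the backward propagator. Let $\widetilde S_{t,t'}$
correspond to another such coefficient $\widetilde\beta$. With
constants depending only on these bounds and on the unit:
\begin{enumerate}
\item[(a)] $(\phi,L(t)\phi)\le C\|\phi\|^2-c\|\phi\|_+^2$;
\item[(b)] $\|S_{t,t'}\phi\|\le Ce^{-\lambda(t'-t)}\|\phi\|$, and
likewise for $\|\cdot\|_+$;
\item[(c)] $\|(S_{t,t'}-\widetilde S_{t,t'})\phi\|
\le C\|\phi\|_+\int_t^{t'}\|\beta-\widetilde\beta\|_{C^s}\,dt''$.
\end{enumerate}
\end{lemma}

\paragraph{Proof} Consider an It\^o unit. Integration by parts gives
\[
|(\phi,\beta\cdot\nabla\phi)|\le C\|\phi\|_+\|\beta\cdot\nabla\phi\|_{H^{s-1}}
\le C\|\phi\|_+\|\phi\| .
\]
The Laplacian contributes $-c\|\phi\|_+^2$, and (a) follows.

The same energy estimate holds at each order from $0$ to $s+1$. It
bounds $S$ on time intervals of length at most one. Applied
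successively at these orders, it also gives
$\|S_{t,t+1}\phi\|_+\le C\operatorname{osc}\phi$.

For a bounded drift, the transition density over unit time is bounded
below by a positive constant \cite{Aro68}. The oscillation therefore
decreases by a fixed factor per unit time. Since
$\operatorname{osc}\phi\le C\|\phi\|$, this proves (b). Statement (c)
follows from (b) and Duhamel's formula.

For a jump unit, $H$ has finite dimension and (a) is immediate. The
positive rates give the lower bound on the transition probabilities,
and the rest of the argument is unchanged. $\Box$

\subsection{Crude bounds on derivatives}

\begin{lemma}\label{lem:reg}
\emph{(a)} Assume \emph{\textbf{(H2)}}. Suppose that a function $\ell$
and its derivatives up to order $k=s+4$ are bounded by a polynomial in
$N$. Then the same holds for $P_t\ell$, uniformly in $t\ge0$.

\emph{(b)} Assume \emph{\textbf{(H2')}}, and put
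\[
[\varphi]_k=\sum_{l=1}^k\ \sum_{i_1,\dots,i_l}
\sup|\nabla_{i_1}\cdots\nabla_{i_l}\varphi| .
\]
For every $k$ there is $C_k$ such that
$[P_t\varphi]_k\le e^{C_kt}[\varphi]_k$ for all smooth functions
$\varphi$ of finitely many units.
\end{lemma}

\paragraph{Proof} (a) For jump units it suffices that $P_t$ does not
increase the supremum norm. For It\^o units, let $Y_l$ be the sum of
the squares of all derivatives of order $l$ of $P_t\ell$.
Differentiating the equation gives
\[
(\partial_t-\cL)Y_l\le-\sigma^2Y_{l+1}+N^C\sum_{j=1}^lY_j,
\qquad 0\le l\le k .
\]
With $\Lambda=1+kN^C/\sigma^2$, the function
$\sum_{l=0}^k\Lambda^{-l}Y_l$ is a subsolution. The maximum principle
bounds it by its initial supremum.

(b) This is a standard estimate \cite{HS81,Lig85}. First freeze all
units outside a finite set. Since the rows of $A$ sum to one, the
coefficients satisfy $[f_o(x_j,u_j)]_k\le C_k$ for each $j$.

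Apply $\nabla_{i_1}\cdots\nabla_{i_l}$ to the equation for
$P_t\varphi$. Use Leibniz's rule and the maximum principle, and sum
over the indices. For jump units Leibniz's rule contains shifted
arguments, which do not affect the supremum norms. We obtain
\[
[P_t\varphi]_k\le[\varphi]_k+C_k\int_0^t[P_{t'}\varphi]_k\,dt' ,
\]
with $C_k$ independent of the finite set. Gronwall's lemma gives the
bound for the truncated systems. These converge to the infinite
system, since the interaction has finite range, and the bound passes
to the limit. $\Box$

\end{document}
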